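\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\numberwithin{equation}{section}
\def\CC{{\mathbb C}}
\def\RR{{\mathbb R}}
\def\PP{{\mathscr P}}
\def\NN{{\mathscr N}}
\def\g{{\mathfrak g}}
\def\p{{\mathfrak p}}
\def\e{{\mathbf e}}
\def\eps{\epsilon}
\def\leq{\leqslant}
\def\geq{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\wt}{wt}

\begin{document}
\title[Characterization of finite type domains in $\CC^n$]{Characterization of finite type domains in $\CC^n$ by their noncompact automorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

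\begin{abstract}
A domain in $\CC^n$ with a boundary orbit accumulation point near which the boundary is smooth, pseudoconvex and of finite type is shown to be biholomorphic to a weighted homogeneous polynomial model. Nothing is assumed about the Levi rank, convexity, boundedness or the approach of the orbit. As a consequence, the smoothly bounded pseudoconvex domains of finite type with noncompact automorphism group are classified.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega$ be a domain in $\CC^n$, $n\geq2$, and give its group $\Aut(\Omega)$ of biholomorphic self-maps the compact-open topology. A point $\xi_0\in\partial\Omega$ is a {\it boundary orbit accumulation point} if $\varphi_j(a)\to\xi_0$ for some $a\in\Omega$ and $\varphi_j\in\Aut(\Omega)$. By H.~Cartan's theorem, a bounded domain has such a point exactly when its group is noncompact.

A central question, surveyed in \cite{IK}, is how much of $\Omega$ can be recovered from the germ of $\partial\Omega$ at $\xi_0$. Wong \cite{W} and Rosay \cite{R} showed that a bounded $\Omega$ is biholomorphic to the ball if $\xi_0$ is strongly pseudoconvex. For points of finite type in the sense of D'Angelo \cite{DA}, the expected models are the following.

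Let $\PP$ be the set of plurisubharmonic polynomials $P$ on $\CC^{n-1}$, without pluriharmonic terms, such that
$$P(t^{1/m_1}z_1,\dots,t^{1/m_{n-1}}z_{n-1})=tP(z)\qquad(t>0)$$
for some even integers $m_k\geq2$, and such that the domain
$$M_P=\{(z,w)\in\CC^{n-1}\times\CC:\ \Re w+P(z)<0\}$$
is of finite type. Call $P$ {\it balanced} if each of its monomials $z^\alpha\bar z^\beta$ satisfies $\sum\alpha_k/m_k=\sum\beta_k/m_k=\frac12$. In that case put $E_P=\{|w|^2+P(z)<1\}$.

\smallskip
{\bf Bedford--Pinchuk theorem} \cite{BP1,BP2}. {\it Let $\Omega$ be smoothly bounded, pseudoconvex and of finite type, with $\Aut(\Omega)$ noncompact. If $\Omega$ is convex, or if its Levi form has corank at most one everywhere, then $\Omega$ is biholomorphic to some $E_P$.}
\smallskip

A local statement was found by Berteloot \cite{Ber} for $n=2$ and extended by Do Duc Thai and Ninh Van Thu \cite{DN}.

\smallskip
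{\bf Do--Ninh theorem.} {\it Let $\partial\Omega$ be smooth, pseudoconvex and of finite type near a boundary orbit accumulation point at which the Levi rank is at least $n-2$. Then $\Omega$ is biholomorphic to $M_P$ with $P=H(z_1)+|z_2|^2+\dots+|z_{n-1}|^2$, where $H$ is homogeneous and subharmonic.}
\smallskip

For higher corank, local results assume either convexity near $\xi_0$ (Gaussier \cite{Ga}), or $h$-extendibility together with a nontangential approach of the orbit (Rong and Zhang \cite{RZ}, Ninh and Nguyen \cite{NN}). The closest global result is the following part of \cite[Theorem 1.2]{Z}.

\smallskip
{\bf Zimmer theorem.} {\it A smoothly bounded pseudoconvex domain of finite type with at least two boundary orbit accumulation points is biholomorphic to a weighted homogeneous polynomial domain.}
\smallskip

It is natural to ask whether any of these additional hypotheses is needed. We prove that none of them is.

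\begin{theorem}\label{T1}
Let $\Omega\subset\CC^n$ be a domain, possibly unbounded, and let $\xi_0\in\partial\Omega$. Assume that
\begin{enumerate}
\item[(a)] near $\xi_0$ the boundary is $C^\infty$, pseudoconvex and of finite type;
\item[(b)] $\varphi_j(a)\to\xi_0$ for some $a\in\Omega$ and some $\varphi_j\in\Aut(\Omega)$.
\end{enumerate}
Then there are $P\in\PP$ and a biholomorphism $\Phi:\Omega\to M_P$. Moreover, $\Phi$ can be chosen to extend to a $C^\infty$ diffeomorphism between neighbourhoods of $\xi_0$ in $\overline\Omega$ and of $0$ in $\overline{M_P}$, with $\Phi(\xi_0)=0$.
\end{theorem}

\begin{theorem}\label{T2}
A bounded pseudoconvex domain in $\CC^n$ with $C^\infty$ boundary of finite type has noncompact automorphism group if and only if it is biholomorphic to $E_P$ for a balanced $P\in\PP$.
\end{theorem}

Every pair $(M_P,0)$ satisfies (a) and (b), so Theorem \ref{T1} describes these pairs completely. The polydisc shows that finite type cannot be omitted from it. Theorem \ref{T2} confirms, among pseudoconvex domains of finite type, the conjecture that the examples of Bedford and Pinchuk are the only ones (see \cite{IK}). We do not address the Greene--Krantz conjecture, which says that finite type at $\xi_0$ is automatic for smoothly bounded domains.

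The main difficulty is to exclude the parabolic case, in which every divergent sequence of automorphisms tends to $\xi_0$. As in \cite{BP1,Ber,DN}, we construct a flow and study its generator at $\xi_0$. The special polydiscs of the corank one case are not available here, so we obtain the flow directly as a limit of translations. We then compare two facts. An orbit point at distance $\eps$ from the boundary can be moved, transversally to the complex tangent space, by much more than $\sqrt\eps$ while staying close to the orbit. In the parabolic case, the second jet of the generator forbids this.

\smallskip
Notations
\begin{itemize}
\item $G=\Aut(\Omega)$, and $\g$ is the set of holomorphic vector fields on $\Omega$ that are complete in real time.
\item $K_\Omega$ and $d_\Omega$ are the Kobayashi metric and distance.
\item $f'$ is the differential of a map or vector field, and $J_f=\det f'$.
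\item $L_v(X)=\sum v_{k\bar l}X_k\bar X_l$; psh means plurisubharmonic.
\item $B(x,r)$ is a Euclidean ball, $B_r=B(0,r)$, and $\e=(0,\dots,0,1)$.
\item u.c.c.\ stands for uniform convergence on compact sets.
\end{itemize}

Section 2 collects the results we quote and their first consequences. Section 3 contains the estimates along an orbit and the construction of the flow. Theorems \ref{T1} and \ref{T2} are proved in Sections 4 and 5.

\section{Definitions and results}

In Sections 2--4 the hypotheses of Theorem \ref{T1} are in force. Choose affine coordinates $x=(z,w)$ with $\xi_0=0$ in which $\Omega$ is given, in a ball $U_0$ about $0$, by
$$\rho=\Re w+F(z,\Im w)<0,\qquad F(0)=0,\quad dF(0)=0.$$
Put $\delta=-\rho$. Let $U\Subset U_0$ be a ball about $0$, to be shrunk finitely many times, and let $\Sigma=\partial\Omega\cap U$. All points of $\Sigma$ are of finite type.

For $x\in\Omega\cap U$ we have $B(x,\delta(x)/2)\subset\Omega$. Also, $x$ lies in a disc $D_x\subset\Omega$ parallel to the $w$-axis, of fixed radius, with $\operatorname{dist}(x,\partial D_x)\approx\delta(x)$. The concentric discs of half the radius lie in a compact set $K_0\subset\Omega$. These discs give the Hopf lemma: every negative psh function $v$ on $\Omega$ satisfies
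\begin{equation}\label{hopf}
v\leq c\,\delta\max_{K_0}v\quad\text{on }\Omega\cap U.
\end{equation}

Finite type is used through the next three results.

\begin{theorem}[{Catlin \cite[Theorem 9.2]{Cat}}]\label{cat}
There are $\beta>0$ and a neighbourhood $U_1$ of $0$ such that, for all small $t>0$, some smooth function $\lambda$ on $U_1\cap\{0<\delta<t\}$ satisfies $|\lambda|\leq1$ and $L_\lambda(X)\geq t^{-\beta}|X|^2$.
\end{theorem}

\begin{theorem}[Bell, Bell--Catlin \cite{Be,BC}]\label{bell}
A CR homeomorphism between $C^\infty$ pseudoconvex hypersurfaces of finite type in $\CC^n$ is of class $C^\infty$.
\end{theorem}

\begin{proposition}[{\cite[Proposition 2.1]{Ber}; see also \cite[Section 2]{DN}}]\label{attr}
The domain $\Omega$ is taut. If $f_j:\omega\to\Omega$ are holomorphic on a domain $\omega$ and $f_j(b)\to\xi\in\Sigma$ for one $b\in\omega$, then $f_j\to\xi$ u.c.c.
\end{proposition}

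Here $b$ may be replaced by points $b_j\to b$, as one sees by composing with small translations near $b$.

We use the standard consequences of tautness \cite[Chapter 5]{Ko}. The domain $\Omega$ is pseudoconvex and hyperbolic. The group $G$ is a Lie group that acts properly, and $\g$ is its Lie algebra. A holomorphic self-map with a fixed point is an automorphism if its Jacobian there has modulus one, and is the identity if its differential there is the identity (Cartan's theorems). If $f:B(y,r)\to\Omega$ is holomorphic and $f(y)$ lies in a fixed compact set, then
\begin{equation}\label{schw}
|f'(y)|\lesssim1/r.
\end{equation}
Finally, each compact subset of $\Omega$ is mapped by some $\varphi_j$ into the contractible set $\Omega\cap U$. Hence
\begin{equation}\label{coh}
H^1(\Omega,\RR)=H^2(\Omega,\RR)=0.
\end{equation}

The level sets of $\rho$ are translates of the boundary, so they are pseudoconvex. Therefore
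\begin{equation}\label{levi}
L_\rho(X)\geq-C|X|\,|\partial\rho(X)|\quad\text{near }0.
\end{equation}

\begin{Lemma}[Diederich--Forn\ae ss \cite{DF}]\label{df}
For $0<\theta<1$ and large $M$, the function $-(\delta e^{-M|x|^2})^\theta$ is psh on $\Omega\cap B_{1/M}$.
\end{Lemma}
\begin{proof}
Put $v=-\log\delta+M|x|^2$ and $q=|\partial\rho(X)|/\delta$. For large $M$,
$$L_v(X)\geq q^2-Cq|X|+M|X|^2\geq\theta(q+|X|)^2\geq\theta|\partial v(X)|^2.$$
Thus $-e^{-\theta v}$ is psh.
\end{proof}

\begin{Lemma}\label{psi}
There is $\kappa\in(0,\frac18]$ such that
\begin{equation}\label{kob}
K_\Omega(x,X)\gtrsim|X|\,\delta(x)^{-\kappa}\qquad(x\in\Omega\cap U).
\end{equation}
Moreover, for $\xi\in\Sigma$ and small $r$ there is a continuous psh function $\Psi_{\xi,r}:\Omega\to[-1,0)$ which equals $-1$ off $B(\xi,2r)$, is at least $-C\delta^{2\kappa}$ on $\Omega\cap B(\xi,r)$, and is such that $\Psi_{\xi,r}-|x|^2$ is psh near $\xi$.
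\end{Lemma}
\begin{proof}
Let $\psi\approx-\delta^{1/2}$ be given by Lemma \ref{df}. Theorem \ref{cat} gives $\beta\leq\frac12$ and, for small $t=2^{-k}$, functions $\lambda_t$ on $\{\psi>-2t\}$ near $0$ with $|\lambda_t|\leq1$ and $L_{\lambda_t}(X)\geq t^{-\beta}|X|^2$. Put
$$v_t=t^\beta(\lambda_t-2+12\psi/t).$$
Then $v_t<0$ and $v_t-|x|^2$ is psh. Where $-2t<\psi\leq-t$ we have
$$v_{2t}-v_t\geq t^\beta\bigl(1-3\cdot2^\beta+12(1-2^{\beta-1})\bigr)>0.$$
So, in a neighbourhood $U_2$ of $0$, the maximum $V$ of those $v_t$ that are defined is locally a finite maximum, and $V-|x|^2$ is psh. Taking $t\approx|\psi|$ gives $-C\delta^{2\kappa}\leq V<0$ with $\kappa=\beta/4$.

Shrink $U$ so that, by Proposition \ref{attr}, every holomorphic map $f$ of the unit disc into $\Omega$ with $f(0)\in U$ sends $\{|\zeta|\leq\frac12\}$ into $U_2$. The mean value inequality for $V\circ f-|f-f(0)|^2$ gives $|f'(0)|^2\lesssim|V(f(0))|$. This is \eqref{kob}.

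Let $0\leq\chi\leq1$ be smooth, equal to $0$ on $B(\xi,r)$ and to $1$ off $B(\xi,3r/2)$. For small $c>0$, take $\Psi_{\xi,r}=\max(V/c-\chi,-1)$, extended by $-1$.
\end{proof}

The proof of the next lemma is a uniform version of a classical argument; compare \cite{FR}.

\begin{Lemma}\label{ext}
Let $\xi,\xi'\in\Sigma$ and $g_j\in G$. Assume that one of the following holds.
\begin{enumerate}
\item[(i)] $(g_j)$ is relatively compact in $G$, and $g_j(x_j)\to\xi'$ for some $x_j\to\xi$.
\item[(ii)] $g_j(a)\to\xi'$, and $\xi$ is not a cluster point of $(g_j^{-1}(a))$.
\end{enumerate}
Then there is a ball $B$ about $\xi$ such that the $g_j$, for large $j$, extend to an equicontinuous family of $C^\infty$ local diffeomorphisms $\overline\Omega\cap B\to\overline\Omega\cap U$. In case (ii), $g_j\to\xi'$ uniformly on $\overline\Omega\cap B$.
\end{Lemma}
\begin{proof}
In case (ii), Proposition \ref{attr} also provides $x_j\to\xi$ with $g_j(x_j)\to\xi'$. It shows too that $g_j^{-1}(K_0)$ misses $B(\xi,2r)$ for small $r$ and large $j$. So in both cases $\Psi_{\xi,r}\circ g_j^{-1}\leq-c$ on $K_0$.

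If $x\in\Omega\cap B(\xi,r)$ and $g_j(x)\in U$, then \eqref{hopf} gives $\delta(g_j(x))\lesssim\delta(x)^{2\kappa}$. Then \eqref{kob} gives $|g_j'(x)|\lesssim\delta(x)^{2\kappa^2-1}$. Join nearby points $x,y$ by the polygon through $x-T\e$ and $y-T\e$, where $T=C|x-y|$. As long as the image of this path stays in $U$, its length is $O(|x-y|^{2\kappa^2})$. Starting from $x_j$, we see that the image cannot leave a fixed compact neighbourhood of $\xi'$ in $U$ if $B$ is small. Hence the $g_j$ are uniformly H\"older on $\Omega\cap B$. With Proposition \ref{attr}, this also proves the last assertion.

The extension of $g_j$ maps $\Sigma\cap B$ into $\Sigma$. The argument just given, applied to a constant sequence, extends $g_j^{-1}$ continuously near the image points. By Theorem \ref{bell} both maps have smooth boundary values, so both are smooth up to the boundary.
\end{proof}

\section{Estimates along the orbits}

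\subsection{Distance to the boundary}

We first show that $\delta$ varies little, on a logarithmic scale, along holomorphic maps. Sharper estimates of this kind for discs in smoothly bounded domains are due to Edigarian \cite{Ed}.

\begin{Lemma}\label{har}
Let $f_j:\omega\to\Omega$ be holomorphic on a domain $\omega\subset\CC^m$. Let $b_j\to b\in\omega$, suppose $f_j(b_j)\to0$, and put $\eps_j=\delta(f_j(b_j))$. Then, uniformly on each compact $K\subset\omega$ and for each $k$,
$$\delta\circ f_j=\eps_j^{1+o(1)},\qquad\|\rho\circ f_j\|_{C^k(K)}\leq\eps_j^{1+o(1)},\qquad|f_j'|\leq\eps_j^{\kappa+o(1)}.$$
\end{Lemma}
\begin{proof}
We may assume $b_j\in K$. Take domains $K\subset\omega'\Subset\omega''\Subset\omega$ and fix $\theta<1$. Negative psh functions $v$ on $\omega''$ satisfy $\int_{\omega'}|v|\lesssim|v(y)|$ for $y\in K$. Since $f_j\to0$ u.c.c., Lemma \ref{df} gives
$$\int_{\omega'}\delta\circ f_j\lesssim\delta(f_j(y))^\theta$$
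for large $j$. Each derivative of $\rho\circ f_j$ is bounded on $\omega'$, uniformly in $j$. For large $N$ we have the interpolation inequality
\begin{equation}\label{interp}
\|v\|_{C^k(K)}\lesssim\|v\|_{L^1(\omega')}^\theta\|v\|_{C^N(\omega')}^{1-\theta}.
\end{equation}
Therefore
$$\eps_j\leq\|\rho\circ f_j\|_{C^k(K)}\lesssim\delta(f_j(y))^{\theta^2}\qquad(y\in K).$$
As $\theta<1$ is arbitrary, the first two assertions follow. The third then follows from \eqref{kob}.
\end{proof}

\subsection{Translation of orbit points}

Let $\Theta=\arg\rho_w$, with $\Theta(0)=0$.

\begin{Lemma}\label{theta}
On $U$ we have $|L_\Theta(X)|\lesssim|X|\bigl(|L_\rho(X)|+|X|\,|\partial\rho(X)|\bigr)^{1/2}$.
\end{Lemma}
\begin{proof}
Let $\partial_v$ be holomorphic differentiation along a unit vector $v$ in the $z$-space. Put $q=\partial_v\rho/\rho_w$, $Y=\partial_v-q\partial_w$ and $\lambda=L_\rho(Y)$. Since $\lambda\geq0$ in a full neighbourhood of $\overline U$, we have $|\nabla\lambda|\lesssim\sqrt\lambda$ on $U$, uniformly in $v$.

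Direct differentiation gives $\bar Yq=\lambda/\rho_w$ and $q_w=Y\log\rho_w$. Differentiating the first identity in $w$, we get
$$(\lambda/\rho_w)_w=\bar Yq_w-|q_{\bar w}|^2=L_{\log\rho_w}(Y)-\lambda\rho_{ww}/\rho_w^2-|q_{\bar w}|^2.$$
The last term is real, so the imaginary part of this identity gives $|L_\Theta(Y)|\lesssim\sqrt\lambda$.

Any vector has the form $X=tY+(\partial\rho(X)/\rho_w)\e$ for a suitable $v$, with $0\leq t\leq|X|$. Both $L_\Theta(X)-t^2L_\Theta(Y)$ and $L_\rho(X)-t^2\lambda$ are $O(|X|\,|\partial\rho(X)|)$. The lemma follows.
\end{proof}

For $x$ near $0$ and small real $s$, let $x[s]$ be the point with the same $z$ and the same $\delta$ as $x$, and with $\Im w$ increased by $s$. The map $x\mapsto x[s]$ need not be holomorphic. The next lemma provides a holomorphic substitute.

\begin{Lemma}\label{shift}
Let $g_j\in G$, let $a_j$ converge in $\Omega$, and suppose $p_j=g_j(a_j)\to0$. Put $\eps_j=\delta(p_j)$ and let $|s_j|\leq\eps_j^{1/2-\kappa/4}$. Then there are holomorphic maps $S_j:\Omega\to\CC^n$ such that
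$$S_j(p_j)=p_j[s_j],\qquad J_{S_j}(p_j)\to1,$$
and $S_j(g_j(K))\subset\Omega$ for each compact $K\subset\Omega$ and all large $j$.
\end{Lemma}
\begin{proof}
Extend $\Theta$ smoothly from $U$ to $\CC^n$ and put $\Theta_j=\Theta\circ g_j$. By Lemmas \ref{har} and \ref{theta}, $|\partial\bar\partial\Theta_j|\leq\eps_j^{1/2+\kappa+o(1)}$ on compact sets. By \eqref{interp},
$$\eps_j^{-(1+\kappa)/2}\,i\partial\bar\partial\Theta_j\to0\quad\text{in }C^\infty(\Omega).$$
Pseudoconvexity and \eqref{coh} imply that $i\partial\bar\partial$ maps $C^\infty(\Omega,\RR)$ onto the Fr\'echet space of closed real $(1,1)$-forms. The open mapping theorem gives real functions $r_j$ with
$$\partial\bar\partial r_j=\partial\bar\partial\Theta_j,\qquad r_j(a_j)=0,\qquad r_j=O(\eps_j^{(1+\kappa)/2})\text{ on compact sets}.$$
By \eqref{coh} there are holomorphic functions $b_j$ on $\Omega$ with $b_j(a_j)=0$ and
\begin{equation}\label{imb}
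\Im b_j=r_j-\Theta_j+\Theta(p_j).
\end{equation}
On compact sets $|\Im b_j|\leq\eps_j^{\kappa+o(1)}$, and hence $|b_j|\leq\eps_j^{\kappa+o(1)}$. Write $p_j[s_j]=p_j+\zeta_j\e$, so that $|\zeta_j|\lesssim|s_j|$, and define
$$S_j(y)=y+\zeta_j\exp\bigl(b_j(g_j^{-1}(y))\bigr)\e.$$

Taylor's formula gives
$$\rho(y+\zeta\e)-\rho(y)=2\Re(\zeta\rho_w(y))+R(y,\zeta),$$
where $R$ and $\nabla_yR$ are $O(|\zeta|^2)$ and $\nabla_\zeta R=O(|\zeta|)$. At $(p_j,\zeta_j)$ the left side vanishes, so $\Re(\zeta_j\rho_w(p_j))=O(s_j^2)$. Now let $y=g_j(x)$ and $\zeta=\zeta_je^{b_j(x)}$ with $x\in K$. By \eqref{imb},
$$\zeta\rho_w(y)=\zeta_j\rho_w(p_j)\,\tau e^{ir_j(x)},\qquad\tau\in\RR,\quad|\tau-1|\leq\eps_j^{\kappa+o(1)}.$$
Subtracting the two instances of Taylor's formula, we obtain
$$|\rho(S_j(y))-\rho(y)|\lesssim s_j^2\eps_j^{\kappa+o(1)}+|s_j|\eps_j^{(1+\kappa)/2}\lesssim\eps_j^{1+\kappa/4}.$$
Since $\delta(y)=\eps_j^{1+o(1)}$, it follows that $S_j(y)\in\Omega$.

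By tautness, $g_j^{-1}$ maps the disc $\{p_j+\zeta\e:|\zeta|\leq\eps_j/4\}$ into a fixed compact set. On this disc $\Im b_j\circ g_j^{-1}=O(\eps_j^{(1+\kappa)/2})$, by \eqref{imb}. Hence
$$J_{S_j}(p_j)-1=\zeta_j\,\partial_w(b_j\circ g_j^{-1})(p_j)=O(\eps_j^{\kappa/4}).\qedhere$$
\end{proof}

From now on $p_j=\varphi_j(a)$ and $\eps_j=\delta(p_j)$.

\begin{proposition}\label{long}
The distance $d_\Omega(p_j[s],Ga)$ from $p_j[s]$ to the orbit of $a$ tends to $0$, uniformly for $|s|\leq\eps_j^{1/2-\kappa/4}$.
\end{proposition}
\begin{proof}
Suppose not. The distance is continuous in $s$ and vanishes at $s=0$. So, along a subsequence, $d_\Omega(p_j[s_j],Ga)=r$ for some $s_j$ in the given range and some $r>0$. We may take $r$ so small that the closed Kobayashi ball of radius $2r$ about $a$ is compact. After passing to a further subsequence, there are $g_j\in G$ with $a_j=g_j^{-1}(p_j[s_j])\to a'\in\Omega$. Then $d_\Omega(a',Ga)=r$.

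Lemma \ref{shift} gives maps $S_j$ for the data $(\varphi_j,a,s_j)$ and $\tilde S_j$ for the data $(g_j,a_j,-s_j)$. By tautness, subsequences of $g_j^{-1}S_j\varphi_j$ and $\varphi_j^{-1}\tilde S_jg_j$ converge to self-maps $T$ and $\tilde T$ of $\Omega$, with $T(a)=a'$ and $\tilde T(a')=a$. The maps $\tilde TT$ and $T\tilde T$ have Jacobian $1$ at their fixed points $a$ and $a'$, so they are automorphisms. Thus $T\in G$ and $a'\in Ga$, a contradiction.
\end{proof}

\subsection{Normality of the families of flows}

The following notion is modelled on the field $\partial_w$ and the function $\Re w+P$ on $M_P$. For the general relation between complex flows and psh functions, see \cite{Fo}.

\begin{define}
A holomorphic vector field $Z$ on $\Omega$ is a {\it translation field} if there is a psh function $u:\Omega\to[-\infty,0)$, $u\not\equiv-\infty$, such that $Zu=\frac12$ as distributions and the complex flow $h_\zeta(x)$ of $Z$ is defined on
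$$W=\{(\zeta,x)\in\CC\times\Omega:\ \Re\zeta+u(x)<0\}.$$
We call $u$ a {\it potential} of $Z$.
\end{define}

For such a field, $Z\not\equiv0$, $iZ\in\g$, and $h_\zeta$ is a self-map of $\Omega$ when $\Re\zeta\leq0$. Integration of $Zu=\frac12$ and the Schwarz lemma on the orbits give
\begin{equation}\label{pot}
u\circ h_\zeta=u+\Re\zeta,\qquad K_\Omega(x,Z(x))\leq\frac1{2|u(x)|}.
\end{equation}

\begin{Lemma}\label{lim}
Let $Z_j$ be holomorphic vector fields on $\Omega$, and let $u_j$ be negative functions on domains exhausting $\Omega$. Assume that $u_j\to u$ in $L^1_{loc}$, with $u$ psh and $u\not\equiv0$. Assume also that for each $\omega\Subset\Omega$, each $\tau>0$ and all large $j$:
\begin{enumerate}
\item[(1)] $u_j+\tau|x|^2$ is psh and $|Z_ju_j-\frac12|\leq\tau$ on $\omega$;
\item[(2)] if $x\in\omega$ and $u_j(x)<-\tau$, the orbit of $Z_j$ through $x$ is defined on $\{|\zeta|<1/\tau,\ \Re\zeta+u_j(x)<-\tau\}$.
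\end{enumerate}
Then a subsequence of $(Z_j)$ converges to a translation field with potential $u$, and the flows converge u.c.c.\ on $W$.
\end{Lemma}
\begin{proof}
The maximum principle gives $u<0$, so $W$ is a domain containing $\{0\}\times\Omega$. By Hartogs' lemma, on each compact subset of $W$ we have $\Re\zeta+u_j\leq-c<0$ for large $j$. Hence the flows are defined on domains exhausting $W$. They equal the identity at $\zeta=0$, so by tautness a subsequence converges to a map $h:W\to\Omega$. Then $Z_j\to Z=\partial_\zeta h|_{\zeta=0}$, the map $h$ is the flow of $Z$, and $Zu=\lim Z_ju_j=\frac12$.
\end{proof}

Fix a closed ball $B^*\subset\Omega$ about $a$, and put
$$t_j=\min_{B^*}\delta\circ\varphi_j=\eps_j^{1+o(1)},\qquad\e_j=\frac{t_j\,\e}{2\rho_w(p_j)},\qquad R_j=\eps_j^{-\kappa/4}.$$
For $|y-p_j|\leq\eps_j^{\kappa+o(1)}$ and $|\zeta|\leq2R_j$, Taylor's formula gives
\begin{equation}\label{tr}
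\rho(y+\zeta\e_j)=\rho(y)+t_j\Re\zeta+O(\eps_j^{1+\kappa/2}).
\end{equation}
Let $Z_j=\varphi_j^*\e_j$ be the pull-back of the constant field $\e_j$. Its flow is
$$h^j_\zeta(x)=\varphi_j^{-1}(\varphi_j(x)+\zeta\e_j).$$

\begin{proposition}\label{exist}
A subsequence of $(Z_j)$ converges, together with its flows, to a translation field $Z_\infty$.
\end{proposition}
\begin{proof}
Put $u_j=\rho\circ\varphi_j/t_j$. By \eqref{levi} and Lemma \ref{har}, $L_{u_j}(X)\geq-\eps_j^{\kappa+o(1)}|X|^2$ on compact sets. Also $Z_ju_j=(\rho_w\circ\varphi_j)/(2\rho_w(p_j))\to\frac12$ u.c.c. This is condition (1) of Lemma \ref{lim}, and condition (2) follows from \eqref{tr}. Since $u_j<0$ and $\max_{B^*}u_j=-1$, a subsequence converges in $L^1_{loc}$ to a psh function $u$, and $u\leq-1$ almost everywhere on $B^*$. So Lemma \ref{lim} applies.
\end{proof}

\section{Proof of Theorem \ref{T1}}

\subsection{The parabolic case does not occur}

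\begin{proposition}\label{hyp}
There are $g_j\in G$ such that $g_j(a)\to0$ and $0$ is not a cluster point of $(g_j^{-1}(a))$.
\end{proposition}

We argue by contradiction. Throughout this subsection we assume that, for all sequences in $G$,
\begin{equation}\tag{P}
g_j(a)\to0\quad\Longrightarrow\quad g_j^{-1}(a)\to0.
\end{equation}
We fix one of the functions $\Psi=\Psi_{0,r}$ of Lemma \ref{psi}.

\begin{Lemma}\label{par}
The following statements hold.
\begin{enumerate}
\item[(a)] For small $r$, $\varphi_j\to0$ uniformly on $\Omega\setminus B_r$. Every divergent sequence in $G$ tends to $0$ u.c.c.
\item[(b)] Each $g\in G$ is smooth near $0$ in $\overline\Omega$, with $g(0)=0$ and $dw\circ g'(0)=dw$. For each $k$, every compact subset of $G$ is bounded in $C^k$ near $0$, and every $X\in\g$ is $C^k$ near $0$, with $X(0)=0$.
\item[(c)] If $X\in\g\setminus\{0\}$ generates a relatively compact group, then $X$ has a zero in $\Omega$ and $X'(0)$ is not nilpotent.
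\end{enumerate}
\end{Lemma}
\begin{proof}
(a) By (P), Proposition \ref{attr} and Lemma \ref{ext}(ii), $\varphi_j^{-1}\to0$ uniformly on $\Omega\cap\partial B_{r'}$ for each small $r'$. So $\varphi_j(\Omega\setminus B_r)$ misses $\partial B_{r'}$ for large $j$. This set is connected, because $\Omega\cap\partial B_r$ is connected, and it meets $B_{r'}$. Hence it lies in $B_{r'}$.

Suppose that $(g_k)$ diverges and $g_k(a)\notin B_r$ for all $k$. Then $\varphi_jg_k(a)\to0$ as $j\to\infty$, uniformly in $k$. By (P) the same holds for $g_k^{-1}\varphi_j^{-1}(a)$. So for each small $r'$ there is $b\in\Omega$ with $g_k^{-1}(b)\in B_{r'}$ for all $k$. These points can cluster only on $\Sigma$, and Proposition \ref{attr} gives $\limsup|g_k^{-1}(a)|\leq r'$. Thus $g_k^{-1}(a)\to0$, which contradicts (P).

(b) If $(g_j)$ is relatively compact, then $g_j(p_j)\to0$ by (a). So Lemma \ref{ext}(i) shows that the elements of any compact subset of $G$ fix $0$, are equicontinuous at $0$, and are smooth on a common set $\overline\Omega\cap\overline{B_r}$.

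Apply this to a compact neighbourhood of the identity. The conditions $\|g\|_{C^k(\Omega\cap B_r)}\leq m$ are closed, so by Baire's theorem one of them holds on a nonempty open set $O\subset G$. A compact subset of $G$ is covered by finitely many translates $g_iO$, and is therefore bounded in $C^k$ near $0$.

Consequently the flow $f_t$ of $X\in\g$ depends continuously on $t\in[0,1]$ in $C^{k+1}$ near $0$. For small $\tau>0$, the identity
$$\Bigl(\int_0^\tau f_t'(x)\,dt\Bigr)X(x)=f_\tau(x)-x$$
shows that $X$ is $C^k$ near $0$ and that $X(0)=0$.

Write $\rho\circ g=\mu_g\rho$ near $0$, with $\mu_g>0$ smooth. If $\mu_g(0)>1$, then $|(g^k)'(0)|\to\infty$. So $(g^k)$ diverges and $g^k(a)\to0$. But then $\delta(g^{k+1}(a))/\delta(g^k(a))\to\mu_g(0)>1$, which is absurd. The same applies to $g^{-1}$, so $\mu_g(0)=1$. As $g'(0)$ is complex linear, $dw\circ g'(0)=dw$.

(c) We use Bochner's averaging over the closure $\mathbb T$ of the group. The map $\Lambda=\int_{\mathbb T}g'(0)^{-1}g\,dg$ is $C^1$ near $0$, with $\Lambda'(0)=I$ and $\Lambda\circ g=g'(0)\Lambda$. The vector $v=-\int_{\mathbb T}g'(0)\e\,dg$ is fixed by every $g'(0)$, and $dw(v)=-1$. So $\Lambda^{-1}(sv)$ is a fixed point of $\mathbb T$ in $\Omega$ for small $s>0$. If $X'(0)$ were nilpotent, the bounded group $\exp(tX'(0))$ would be trivial. Then $\Lambda\circ g=\Lambda$ on $\mathbb T$, and $X=0$.
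\end{proof}

Let $\NN$ be the set of translation fields $Z$ such that $Z'(0)$ is nilpotent.

We need a one-variable form of the Hopf lemma. Let $v<0$ be subharmonic on $\{\Re\zeta<4c_0,\ |\zeta|<2R\}$, with $R$ large, and let $v\leq-c_1<0$ on $\{|\zeta|\leq2c_0\}$. Then
\begin{equation}\label{hopf2}
v(\zeta)\leq-c(1+|\zeta|)^{-2}\qquad(\Re\zeta\leq0,\ |\zeta|\leq R),
\end{equation}
where $c>0$ depends only on $c_0$ and $c_1$. To see this, compare $-v$ with the harmonic function $\Re(c_0-\zeta)\bigl(|\zeta-c_0|^{-2}-(3R/2)^{-2}\bigr)$ on the half-annulus $\{\Re\zeta<c_0,\ c_0<|\zeta-c_0|<3R/2\}$.

\begin{Lemma}\label{jac}
Let $Z$ be a translation field without zeros. Then $h_\zeta\to0$ u.c.c.\ as $\zeta\to\infty$ with $\Re\zeta\leq0$. Moreover, $Z\in\NN$ if and only if
\begin{equation}\label{poly}
|J_{h_{-\sigma}}(a)|\geq\sigma^{-C}\quad\text{for some $C$ and all large }\sigma.
\end{equation}
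Fields in $\NN$ have no zeros.
\end{Lemma}
\begin{proof}
Isotropy groups are compact. So, by Lemma \ref{par}(c), a translation field has a zero exactly when $(h_{it})$ is relatively compact, and this does not happen for fields in $\NN$.

A one-parameter subgroup that is not relatively compact diverges. Hence $h_{it}(a)\to0$ as $|t|\to\infty$. For a cut-off function $\chi$ supported near $0$ and a large $C$, the function $\chi\log|x|+C\Psi$ is negative and psh on $\Omega$. It tends to $-\infty$ at $0$ and is bounded away from $0$ in the sense that it is bounded outside each ball $B_r$. Its composition with $\zeta\mapsto h_\zeta(a)$ is dominated by the Poisson integral of its values on $i\RR$, so it tends to $-\infty$ as $\zeta\to\infty$. With Proposition \ref{attr}, this gives the first assertion.

It follows that $M(\zeta)=h_\zeta'(a)$ is bounded on the half-plane. It satisfies $dM/d\zeta=A(\zeta)M$, where $A(\zeta)=Z'(h_\zeta(a))\to Z'(0)$. By Cauchy's estimates, $M^{(k)}(-\sigma)=O(\sigma^{-k})$ and the derivatives of $A$ at $-\sigma$ tend to $0$. Hence
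$$M^{(k)}(-\sigma)M(-\sigma)^{-1}\to Z'(0)^k.$$
If \eqref{poly} holds, then $M(-\sigma)^{-1}=O(\sigma^C)$, so $Z'(0)^k=0$ for $k>C$.

Conversely, let $Z\in\NN$. Then $\operatorname{tr}A(\zeta)\to0$, so $\log|\det M(\zeta)|=o(|\zeta|)$. Applying \eqref{hopf2} to $\Psi(h_\zeta(a))$ gives $\delta(h_{it}(a))\gtrsim|t|^{-1/\kappa}$ for large $|t|$. Then \eqref{schw}, applied to $h_{-it}$, gives $|\det M(it)|\gtrsim|t|^{-n/\kappa}$. By the Phragm\'en--Lindel\"of principle, $\log|\det M(\zeta)|+\frac n\kappa\log|2-\zeta|$ is bounded below on the half-plane. This proves \eqref{poly}.
\end{proof}

\begin{Lemma}\label{nil}
The field $Z_\infty$ of Proposition \ref{exist} belongs to $\NN$.
\end{Lemma}
\begin{proof}
Take $r$ so small that $\Psi\gtrsim-\delta^{2\kappa}$ and $\Psi-|x|^2$ is psh on $\Omega\cap B_{4r}$. By Lemma \ref{par}(a) there is $A\in G$ with $A(\Omega\setminus B_r)\subset B_r$. By Lemma \ref{ext}(i), $\log|J_A|$ is smooth on $\overline\Omega\cap\{2r\leq|x|\leq3r\}$. Let $\chi$ be smooth, equal to $0$ on $B_{2r}$ and to $1$ off $B_{3r}$. For large $C$ the function
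$$m=\chi\log|J_A|-C\Psi$$
is plurisuperharmonic on $\Omega$. Put $A_y=\mathrm{id}$ if $y\in B_{2r}$, and $A_y=A$ otherwise. Then $A_y(y)\in B_{2r}$ and $m(y)=\log|J_{A_y}(y)|+O(1)$.

Fix $x\in\Omega$. By \eqref{tr} and the proof of Lemma \ref{lim}, $y=h^j_\zeta(x)$ is defined for $\Re\zeta<4c_0$, $|\zeta|<2R_j$, and stays in a fixed compact set for $|\zeta|\leq2c_0$. Here $c_0>0$ does not depend on $j$. Let $H_j=\{\Re\zeta\leq0,\ |\zeta|\leq R_j\}$. For $\zeta\in H_j$ put
$$\tilde y=A_y(y),\qquad f=\varphi_j\circ A_y^{-1},\qquad\tilde B=B(\tilde y,\delta(\tilde y)/4).$$
Applying \eqref{hopf2} to $\Psi(h^j_\zeta(x))$ and to $\Psi(A(h^j_\zeta(x)))$ gives $\delta(\tilde y)\gtrsim(1+|\zeta|)^{-1/\kappa}$. The function
$$v_j(\zeta)=\log|J_{h^j_\zeta}(x)|+m(h^j_\zeta(x))=\log\Bigl|\frac{J_{\varphi_j}(x)}{J_f(\tilde y)}\Bigr|+O(1)$$
is superharmonic. We claim that
\begin{equation}\label{vj}
v_j\geq-C\log|2-\zeta|\quad\text{on }\partial H_j,
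\end{equation}
with $C$ independent of $j$. Note that $f(\tilde y)=\varphi_j(x)+\zeta\e_j\to0$. So Proposition \ref{attr} and Lemma \ref{har} apply to $f$ on the double of $\tilde B$, rescaled to a fixed ball. They apply for every choice of $\zeta=\zeta_j\in H_j$, so their conclusions are uniform in $\zeta$.

Let $|\zeta|=R_j$. Since $f(\tilde B)\subset U$, we have $|J_f(\tilde y)|\lesssim\delta(\tilde y)^{-n}$. By \eqref{schw} for $\varphi_j^{-1}$, we have $|J_{\varphi_j}(x)|\geq\eps_j^{n+o(1)}\geq R_j^{-5n/\kappa}$. This gives \eqref{vj} on the arc.

Let $\Re\zeta=0$. Then $\delta(f(\tilde y))=\eps_j^{1+o(1)}$ by \eqref{tr}. By Lemma \ref{har}, $\delta\circ f=\eps_j^{1+o(1)}$ and $|f-p_j|\leq\eps_j^{\kappa+o(1)}$ on $\tilde B$. By \eqref{tr} again, $f-\zeta\e_j$ maps $\tilde B$ into $\Omega$. The map $\varphi_j^{-1}\circ(f-\zeta\e_j)$ sends $\tilde y$ to $x$, so \eqref{schw} gives $|J_f(\tilde y)/J_{\varphi_j}(x)|\lesssim\delta(\tilde y)^{-n}$. This gives \eqref{vj} on the diameter.

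By the minimum principle, \eqref{vj} holds on $H_j$. In the limit, the flow of $Z_\infty$ satisfies
\begin{equation}\label{jx}
|J_{h_{-\sigma}}(x)|\,e^{m(h_{-\sigma}(x))}\geq(2+\sigma)^{-C(x)}\qquad(\sigma\geq0).
\end{equation}

Suppose $Z_\infty(x)=0$. Then $h_\zeta'(x)=\exp(\zeta Z_\infty'(x))$ is bounded for $\Re\zeta\leq0$, so $Z_\infty'(x)$ is diagonalizable with nonnegative eigenvalues. By \eqref{jx} they all vanish. Cartan's theorem then gives $Z_\infty\equiv0$, which is false. So $Z_\infty$ has no zeros and $h_{-\sigma}(a)\to0$. As $m$ is bounded near $0$, \eqref{jx} implies \eqref{poly}.
\end{proof}

The next lemma says that the normal component of a field in $\NN$ vanishes to order exactly two. It is in the spirit of the Burns--Krantz theorem \cite{BK} and its extension \cite{LQWZ}, where vanishing conditions are imposed on all components. We use $z$ and $s=\Im w$ as coordinates on $\Sigma$, and write $O(3)$ for terms of third order.

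\begin{Lemma}\label{ell}
If $Z\in\NN$, then $Z\rho|_\Sigma=\frac12\ell(Z)s^2+O(3)$ with $\ell(Z)>0$. Moreover, $g^*Z\in\NN$ and $\ell(g^*Z)=\ell(Z)$ for all $g\in G$.
\end{Lemma}
\begin{proof}
{\it Step 1: the speed of the orbit.} Put $\gamma(\sigma)=h_{-\sigma}(a)$. The maps $h_{-\sigma}$ are uniformly bounded near $a$ and satisfy \eqref{poly}. By the inverse function theorem, $h_{-\sigma}(\Omega)\supset B(\gamma(\sigma),\sigma^{-N})$ for some $N$ and all large $\sigma$. On this ball the potential satisfies $u<-\sigma$.

Compare $u$ on the disc $D_{\gamma(\sigma)}$ with the Green function with pole $\gamma(\sigma)$. At the centre of the disc we get
$$u\leq-c\,\sigma\,\delta(\gamma(\sigma))/\log\sigma.$$
Since $Z$ has no zeros, $u$ is bounded on $K_0$ by \eqref{pot}. Hence $\delta(\gamma)\lesssim\sigma^{-1}\log\sigma$. By \eqref{kob} and \eqref{pot}, $|Z(\gamma)|\lesssim\delta(\gamma)^\kappa/\sigma\lesssim\sigma^{-1-\kappa/2}$. Integration gives $|\gamma|\lesssim\sigma^{-\kappa/2}$. Therefore
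\begin{equation}\label{int}
\int^\infty\bigl(|Z(\gamma)|+|\gamma|\,\delta(\gamma)\bigr)\,d\sigma<\infty.
\end{equation}

{\it Step 2: the second jet.} Neither the lemma nor \eqref{int} is affected by a local holomorphic change of coordinates tangent to the identity. After adding a quadratic polynomial to $w$, we may thus assume in this proof that $F=H(z,z)+O(3)$, with $H\geq0$ Hermitian.

Put $f=Z\rho$. On $\Sigma$ near $0$ the function $f$ is real, because $iZ$ is tangent to $\Sigma$. We have
\begin{equation}\label{ode}
\frac d{d\sigma}\delta(h_{-\sigma}(x))=2\Re f(h_{-\sigma}(x)),
\end{equation}
and these orbits never leave $\Omega$. So $f\geq0$ on $\Sigma$ near $0$.

By Lemma \ref{par}(b), the $w$-component of $Z$ has no linear part. Let $Q(z,w)$ be its quadratic part, and let $A_0$ be the restriction of $Z'(0)$ to the $z$-space. On $\Sigma\cap\{s=0\}$,
$$f=\tfrac12Q(z,0)+H(A_0z,z)+O(3).$$
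Since $f$ is real, $Q(z,0)=0$ and $A_0$ is $H$-symmetric. So $A_0$ induces on $\CC^{n-1}/\ker H$ an operator that is both self-adjoint and nilpotent, hence zero. Thus $H(A_0z,z)=0$. The quadratic part of $f|_\Sigma$ is nonnegative and vanishes for $s=0$, so it equals $\frac12\ell s^2$ with $\ell\geq0$. Since $f(0,w)=\frac12Q(0,w)+O(3)$, we also get $\partial_{\Re w}^2f(0)=-\ell$.

For $g\in G$, the field $g^*Z$ has potential $u\circ g$ and nilpotent linear part. On $\Sigma$ we have $(Z\rho)\circ g=\mu_g\cdot(g^*Z)\rho$. So Lemma \ref{par}(b) gives $\ell(g^*Z)=\ell(Z)$.

{\it Step 3: positivity.} Suppose $\ell=0$. For $x\in\Omega$ near $0$, put $\delta=\delta(x)$ and $\hat x=x+\delta\e\in\Sigma$. Then
$$f(x)=f(\hat x)-\delta\,\partial_{\Re w}f(\hat x)+O(|x|\delta^2).$$
In terms of the tangential derivative $\partial_s=\partial_{\Im w}-F_s\partial_{\Re w}$,
$$(1+iF_s)\,\partial_{\Re w}f=2f_{\bar w}-i\partial_sf.$$
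At $\hat x$ the number $\partial_sf$ is real, and it is $O(\sqrt{f(\hat x)})$ because $f|_\Sigma\geq0$. Also $F_s=O(|x|)$, and $f_{\bar w}=\sum Z_k\rho_{k\bar w}=O\bigl(|x|(|Z(x)|+\delta)\bigr)$. Hence
\begin{align*}
\Re f(x)&\geq f(\hat x)-C\delta|x|\sqrt{f(\hat x)}-C\delta\bigl(|Z(x)|+|x|\delta\bigr)\\
&\geq-C'\delta\bigl(|Z(x)|+|x|\delta\bigr).
\end{align*}
By \eqref{ode} and \eqref{int}, $\log\delta(\gamma(\sigma))$ is bounded below. This contradicts $\gamma(\sigma)\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hyp}]
Assume (P), and fix a norm on the finite-dimensional space $i\g$. We first check that $\{Z\in\NN:\|Z\|=1\}$ is compact. Let $Y_k$ belong to this set, with potentials $u_k$, and let $Y_k\to Y$. At a point where $Y\neq0$, the $u_k$ are bounded by \eqref{pot}. So a subsequence converges in $L^1_{loc}$ to a psh function $u$. We have $Yu=\frac12$, so $u\not\equiv0$. By Lemma \ref{lim}, $Y$ is a translation field, and $Y'(0)$ is nilpotent as a limit of nilpotent matrices.

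The set $\NN$ is invariant under positive scalars, and $\ell$ is the restriction of a linear functional on $i\g$. Hence $\|Z\|\lesssim\ell(Z)$ on $\NN$. By Lemma \ref{nil} we can fix some $Z\in\NN$, and Lemma \ref{ell} gives
\begin{equation}\label{bdd}
\sup_{g\in G}\|g^*Z\|<\infty.
\end{equation}

Let $f=\Re Z\rho$ and $l_j=\eps_j^{1/2-\kappa/4}$. Let $s_j$ be one of $0$, $l_j$, $-l_j$. By Proposition \ref{long}, $p_j[s_j]=g_j(a_j)$ with $g_j\in G$ and $a_j\to a$. By \eqref{bdd} and Lemma \ref{har},
$$|f(p_j[s_j])|\leq|(g_j^*Z)(\rho\circ g_j)(a_j)|\leq\eps_j^{1+o(1)}.$$
On the other hand, in the coordinates $(z,s,\delta)$ we have $\partial_s^2f\geq\frac12\ell(Z)$ near $0$. Hence
$$f(p_j[l_j])+f(p_j[-l_j])-2f(p_j)\geq\tfrac12\ell(Z)\,\eps_j^{1-\kappa/2}.$$
These estimates are incompatible for large $j$. So (P) fails for some sequence, and a subsequence of it has the required properties.
\end{proof}

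\subsection{Construction of the model}

We now pass from a contracting automorphism to a homogeneous model, as Zimmer \cite{Z} does for bounded domains. The normal form for CR contractions is due to Kim and Yoccoz \cite{KY}. We give the short argument needed here, using the iteration scheme of \cite[Appendix]{RR}. Write $\rho_P=\Re w+P(z)$.

\begin{proposition}\label{model}
Let $(g_j)$ be as in Proposition \ref{hyp}, and let $g=g_j$ with $j$ large. Then $g$ has a fixed point $\xi\in\Sigma$, and there is a biholomorphism $\Phi:\Omega\to M_P$, with $P\in\PP$, such that:
\begin{enumerate}
\item[(a)] $\Phi$ extends to a $C^\infty$ local diffeomorphism of the closures near $\xi$ and near $\xi_0$, and $\Phi(\xi)=0$;
\item[(b)] $N=\Phi g\Phi^{-1}$ has the form $(N_1(z),\mu w)$, with $N_1(0)=0$, $0<\mu<1$ and $\rho_P\circ N=\mu\rho_P$.
\end{enumerate}
\end{proposition}
\begin{proof}
{\it Step 1: $g$ is a contraction.} By Lemma \ref{ext}(ii) there is $r$ such that the $g_j$ are smooth on $\overline\Omega\cap B_{2r}$ for large $j$, and tend to $0$ uniformly there. Take $j$ so large that $g(\Omega\cap B_{2r})\subset B_r$.

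The sets $\Omega_k=g^k(\Omega\cap B_{2r})$ decrease. By \eqref{kob}, $d_\Omega(\Omega\setminus\Omega_k,\Omega_{k+1})$ is a positive constant $c$ independent of $k$. Since $d_\Omega$ is a length metric, $d_\Omega(b,\Omega_k)\geq ck$ for a fixed $b\in\Omega\setminus\Omega_0$. The discs $D_y$ give $d_\Omega(b,y)\leq C+C\log(1/\delta(y))$ for $y\in\Omega_0$. So $\sup_{\Omega_k}\delta$ decays exponentially.

By Proposition \ref{attr}, each compact set is mapped into $\Omega_0$ by some iterate of $g$. Then \eqref{kob} gives $|(g^k)'|\lesssim\theta^k$ on compact sets, for some $\theta<1$. In particular $|g^{k+1}(a)-g^k(a)|\lesssim\theta^k$. So $g^k$ converges u.c.c.\ to a point $\xi\in\Sigma\cap\overline{B_r}$, and $g(\xi)=\xi$. For large $k$ we have $a\notin\Omega_k$, that is, $g^{-k}(a)\notin B_{2r}$. By Lemma \ref{ext}(ii),
\begin{equation}\label{basin}
g^k\to\xi\quad\text{uniformly near }\xi_0.
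\end{equation}

All eigenvalues of $A=g'(\xi)$ have modulus at most $\theta$. Otherwise there are numbers $\theta<\theta_1<\theta_2$ and an $A$-invariant splitting $\CC^n=V^+\oplus V^-$, $V^+\neq0$, with norms such that $|Av|\geq\theta_2|v|$ on $V^+$ and $|Av|\leq\theta_1|v|$ on $V^-$. The invertible matrices $g'(g^k(a))$ tend to $A$. For large $k$ they preserve the cone $\{|v^+|\geq|v^-|\}$ and multiply $|v^+|$ there by at least $\theta_1$. This contradicts $|(g^k)'(a)|\lesssim\theta^k$.

{\it Step 2: normal form.} Choose new affine coordinates $(z,w)$ centred at $\xi$, in which $w=2\partial\rho(\xi)$ and the semisimple part of $A$ is $\operatorname{diag}(\lambda_1,\dots,\lambda_{n-1},\mu)$. This is possible because $\partial\rho(\xi)\circ A=\mu\,\partial\rho(\xi)$ with $\mu>0$. Give $z_k$ the weight $\nu_k=\log|\lambda_k|/\log\mu>0$, and give $w$ the weight $\nu_n=1$. Let
$$\Delta_t(z,w)=(t^{\nu_1}z_1,\dots,t^{\nu_{n-1}}z_{n-1},tw).$$

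The Taylor series of $g$ at $\xi$ is holomorphic. By the Poincar\'e--Dulac theorem, a formal map $\hat H$ tangent to the identity conjugates it to a map $N$ that has only resonant monomials. Thus $N$ commutes with the $\Delta_t$, and $N$ and $N^{-1}$ are polynomial. Composition with $N$ acts on the finite-dimensional space of polynomials in $(x,\bar x)$ of weight $\nu$, with eigenvalues of modulus $\mu^\nu$. In particular the maps $N^{-k}$ have bounded degree and coefficients $O(C^k)$.

Let $H_L$ be the Taylor polynomial of $\hat H$ of degree $L$, and put $\Phi_k=N^{-k}H_Lg^k$. Near $\xi$ in $\overline\Omega$ we have $|g^k|\lesssim\theta_3^k$ for some $\theta_3<1$, and $\|g^k\|_{C^m}\leq C_m^k$. The map $H_Lg-NH_L$ vanishes to order $L$ at $\xi$. Hence
$$\|\Phi_{k+1}-\Phi_k\|_{C^m}\lesssim\bigl(\tilde C_m\theta_3^{L-m}\bigr)^k,$$
with $\tilde C_m$ independent of $L$. So $\Phi_k$ converges in $C^m$ when $L$ is large. The same estimate shows that the limit $\Phi$ does not depend on large $L$. Thus $\Phi$ is smooth near $\xi$ in $\overline\Omega$ and holomorphic inside, $\Phi'(\xi)=I$, and $\Phi g=N\Phi$.

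{\it Step 3: the image.} Near $0$ the image of $\Phi$ is defined by a smooth function $\tilde\rho=\Re w+\tilde F(z,\Im w)$ with $d\tilde F(0)=0$. It satisfies $\tilde\rho\circ N=\tilde\mu\tilde\rho$, where $\tilde\mu$ is smooth and $\tilde\mu(0)=\mu$. The part of lowest weight of the Taylor series of $\tilde\rho$ is then an eigenvector of composition with $N$, with eigenvalue $\mu$. So its weight is $1$, and it has the form $\rho_P=\Re w+P(z)$ with $\rho_P\circ N=\mu\rho_P$.

The $i$-th coordinate of $N^k$ is $O(k^C\mu^{k\nu_i})$ on bounded sets. Hence $\mu^{-k}\tilde\rho\circ N^k\to\rho_P$. On the other hand, near $0$,
$$\mu^{-k}\tilde\rho\circ N^k=\tilde\rho\prod_{i<k}\frac{\tilde\mu\circ N^i}\mu,$$
and the product converges to a positive function. So $\{\tilde\rho<0\}$ coincides with $M_P=\{\rho_P<0\}$ near $0$. Since $g^k\to\xi$ on $\Omega$ and $N^k\to0$ on $M_P$, the formula $\Phi=N^{-k}\Phi g^k$ extends $\Phi$ to a biholomorphism $\Omega\to M_P$. With \eqref{basin}, the same formula proves (a).

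The germs $(\partial\Omega,\xi)$ and $(\partial M_P,0)$ are CR diffeomorphic. So $M_P$ is pseudoconvex and of finite type near $0$, and hence everywhere by homogeneity. In particular $P$ is psh, and its restriction to the $z_k$-axis is not harmonic. The Laplacian of this restriction is a nonzero, nonnegative homogeneous polynomial. Therefore $m_k=1/\nu_k$ is an even integer. Finally, absorb the pluriharmonic terms of $P$ into $w$. Then $P\in\PP$. Since $\nu_k\leq\frac12$ for $k<n$, we have $N=(N_1(z),\mu w+N_2(z))$. The pluriharmonic part of the identity $\rho_P\circ N=\mu\rho_P$ gives $N_2=0$.
\end{proof}

Let $E=w\partial_w+\sum m_k^{-1}z_k\partial_{z_k}$ be the generator of the dilations $\Delta_t$. A field $X$ has weight $\nu$ if $\Delta_t^*X=t^\nu X$. Let $\p$ be the space of complete holomorphic fields on $M_P$ that are smooth up to the boundary near $0$.

\begin{Lemma}\label{pol}
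The fields in $\p$ are polynomial, and $\p$ is graded by weight.
\end{Lemma}
\begin{proof}
The dilations act linearly on the finite-dimensional space $\p$. So, for $X\in\p$ and $x\in M_P$, the function
$$t\mapsto\partial^\alpha(\Delta_t^*X)_k(x)=t^{\wt\alpha-\nu_k}(\partial^\alpha X_k)(\Delta_tx)$$
is a combination of functions $t^\lambda(\log t)^i$, with $\lambda$ in a finite set independent of $\alpha$. It is $O(t^{\wt\alpha-1})$ as $t\to0$, so it vanishes when $\wt\alpha$ is large. Thus $X$ is polynomial. Invariance under the $\Delta_t$ gives the grading.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Propositions \ref{hyp} and \ref{model} give $\Phi:\Omega\to M_P$. It remains to move $x_0=\Phi(\xi_0)$ to the origin.

For $\eta\in\Sigma$, consider the fields in $\g$ that are smooth near $\eta$, and let $d(\eta)$ be the real dimension of the space of their values at $\eta$. The function $d$ is lower semicontinuous. Since $d(g_j(\xi))=d(\xi)$ and $g_j(\xi)\to\xi_0$, we get $d(\xi_0)\leq d(\xi)$.

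Let $\p_-$ be the part of $\p$ of negative weight. Fields of nonnegative weight vanish at $0$. Also, $\dim\p_-(\Delta_tx_0)$ does not depend on $t$, and $\Delta_tx_0\to0$ as $t\to0$. Therefore
$$\dim(\p_-+\RR E)(x_0)\leq d(\xi_0)\leq d(\xi)=\dim\p_-(0)\leq\dim\p_-(x_0).$$
So $E-Y$ vanishes at $x_0$ for some $Y\in\p_-$.

Fields in $\p_-$ generate polynomial automorphisms of $\CC^n$ that preserve $M_P$. Let $Y_\nu$ be the component of $Y$ of highest weight $\nu<0$. Since $[E,Y_\nu]=\nu Y_\nu$, conjugation by a suitable element of the flow of $Y_\nu$ removes this component from $E-Y$ and otherwise changes only components of lower weight. After finitely many steps we obtain a polynomial automorphism $T$ preserving $M_P$, with $T_*(E-Y)=E$. The only zero of $E$ is $0$, so $T(x_0)=0$. The map $T\circ\Phi$ has all the required properties.
\end{proof}

\section{Proof of Theorem \ref{T2}}

The link between fields of weight one and balanced polynomials goes back to \cite{BP2}; see also \cite{KMZ}. We prove the form that we need.

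\begin{Lemma}\label{bal}
Let $P\in\PP$, and let $Z$ be a polynomial field of weight one, without zeros in $M_P$, such that $iZ$ is complete on $M_P$. Then $P$ is balanced.
\end{Lemma}
\begin{proof}
Write $Z=(cw^2+w\alpha(z)+\beta(z))\partial_w+wR+S$, where $R$ and $S$ are fields in the $z$-space of weights $0$ and $1$. Tangency of $iZ$ means that $\Im Z\rho_P=0$ when $w=-P+is$. Compare the powers of $s$, and note that $P$, $RP$ and $SP$ have no pluriharmonic terms. This gives
\begin{equation}\label{tan}
c\in\RR,\quad\alpha=\beta=0,\quad\Re RP=cP,\quad\Im SP=P\Im RP.
\end{equation}
Since $Z\neq0$ at the point $o=(0,-1)$, we may rescale so that $c=1$.

Let $E_0=E-w\partial_w$ and $Y=R-2E_0$. Then $\Re YP=0$ and $Y$ has weight $0$, so $Y$ is complete on $M_P$. The field $i(Z-\partial_w)$ is also complete. Both fields vanish at $o$, so their differentials at $o$ are diagonalizable with imaginary eigenvalues. On the $z$-space these differentials are $Y'(0)$ and $-i(2E_0'(0)+Y'(0))$. The matrix $E_0'(0)$ has real eigenvalues and commutes with $Y'(0)$. Hence $Y'(0)=0$, and $Y=0$ by Cartan's theorem. Thus $R=2E_0$.

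Write $P=\sum_{0<\nu<1}P_\nu$ with $E_0P_\nu=\nu P_\nu$, so that $\overline{P_\nu}=P_{1-\nu}$. The last equation in \eqref{tan} becomes
$$SP-\bar SP=2\sum_{\nu',\nu''}(\nu'+\nu''-1)P_{\nu'}P_{\nu''}.$$
Its part of holomorphic weight $\nu<1$ reads
$$\bar SP_\nu=2(1-\nu)\sum_{\nu'+\nu''=\nu}P_{\nu'}P_{\nu''}.$$
Let $\tau$ be the least index with $P_\tau\neq0$. By induction on $k$ and the Leibniz rule, for $\nu<1$ we have
$$\bar S^kP_\nu=0\ \text{ if }\nu<(k+1)\tau,\qquad\bar S^kP_\nu=c_kP_\tau^{k+1}\ \text{ if }\nu=(k+1)\tau,$$
with $c_k>0$.

Suppose $\tau<\frac12$, and let $l\geq2$ be the largest integer with $l\tau<1$. Then $P_{l\tau}\neq0$, so $l\tau\leq1-\tau$, and equality holds by the choice of $l$. Hence
\begin{equation}\label{last}
\bar S^{l-1}\overline{P_\tau}=c_{l-1}P_\tau^l.
\end{equation}
Since $\bar SP_\tau=0$, we have $S\overline{P_\tau}=0$. As $S$ and $\bar S$ commute, applying $S$ to \eqref{last} gives $SP_\tau=0$. Then $\bar S\overline{P_\tau}=0$, so the left side of \eqref{last} vanishes. This contradiction shows that $P=P_{1/2}$.
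\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
If $P$ is balanced, the map
$$(z,w)\mapsto\Bigl(\Bigl(\frac2{1-w}\Bigr)^{2/m_1}z_1,\dots,\Bigl(\frac2{1-w}\Bigr)^{2/m_{n-1}}z_{n-1},\ \frac{1+w}{1-w}\Bigr)$$
is a biholomorphism $M_P\to E_P$. The dilations then show that $\Aut(E_P)$ is noncompact.

Conversely, let $\Omega$ be as in the theorem, with $G$ noncompact. Apply Theorem \ref{T1} at a boundary orbit accumulation point $\xi_0$, and use $\Phi$ to identify $\Omega$ with $M_P$. Choose $t_j\to\infty$ so that $\Delta_{t_j}(a)$ converges to a point $\xi_1\in\partial\Omega$. Since $\Phi$ is bounded near $\xi_0$, we have $\xi_1\neq\xi_0$. Also $\Delta_{t_j}^{-1}(a)\to\xi_0$. So Proposition \ref{model} applies at $\xi_1$ to the sequence $(\Delta_{t_j})$. It gives $t>1$ and a second realization $M_{\tilde P}$ of $\Omega$, with coordinates $(\tilde z,\tilde w)$, in which $\Delta_t$ becomes $(N_1(\tilde z),\mu\tilde w)$.

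The negative psh functions $\rho_P$ and $\rho_{\tilde P}$ satisfy $\rho_P\circ\Delta_t=t\rho_P$ and $\rho_{\tilde P}\circ\Delta_t=\mu\rho_{\tilde P}$. By the Hopf lemma at infinity, a negative subharmonic function $v$ on the left half-plane satisfies $|v(-T)|\gtrsim1/T$ for $T\geq1$. For $\rho_{\tilde P}$ on $\{z=0\}$ this gives $\mu^k\gtrsim t^{-k}$. For $\rho_P$ on $\{\tilde z=0\}$ it gives $t^{-k}\gtrsim\mu^k$. Hence $\mu=1/t$.

The field $Z=\partial_{\tilde w}$ therefore satisfies $\Delta_t^*Z=tZ$. It has no zeros, and $iZ\in\g$. Every automorphism of $\Omega$ is smooth on $\overline\Omega$, by \cite{BL,Cat}. The Baire argument and the integral identity in the proof of Lemma \ref{par}(b), applied on all of $\overline\Omega$, show that every field in $\g$ is smooth on $\overline\Omega$. Thus $iZ\in\p$. By Lemma \ref{pol}, $Z$ is polynomial on $M_P$, and it has weight one. By Lemma \ref{bal}, $P$ is balanced, so $\Omega$ is biholomorphic to $E_P$.
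\end{proof}

\end{document}
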